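\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{The sticky particle flow equation in several dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sticky particle system describes particles which move freely and merge in perfectly inelastic collisions. On the real line it can be solved through the flow equation $\dot X(t)=\E[v_0|X(t)]$. We will show that this equation has a global solution in the plane for all initial data with finite mass and kinetic energy. We also solve it in every dimension when the initial mass has a density and the initial velocity has locally bounded variation. The solutions are sticky at almost every time, and they generate weak solutions which satisfy all convex entropy inequalities.
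\end{abstract}

\section{Introduction}
This paper concerns the {\it sticky particle system} (SPS)
\be\label{SPS}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho v)=0\\
\partial_t(\rho v)+\nabla\cdot(\rho v\otimes v)=0
\end{cases}
\ee
in $\R^d\times(0,\infty)$. We prescribe the initial mass distribution $\rho_0$, which belongs to the space ${\cal P}(\R^d)$ of Borel probability measures, and the initial velocity $v_0\in L^2(\rho_0;\R^d)$. Zel'dovich \cite{Zel} used these equations with $d=3$ to model the aggregation of cold matter in the universe.

The case $d=1$ is well understood. Existence is due to E, Rykov and Sinai \cite{ERS} and to Brenier and Grenier \cite{BG}, and uniqueness is due to Huang and Wang \cite{HW}; see also \cite{NS,HK}. Building on an idea of Dermoune \cite{D1}, Hynd \cite{Hynd} obtained solutions from the {\it sticky particle flow equation}
\be\label{Flow}
\dot X(t)=\E_{\rho_0}[v_0|X(t)]\quad\text{a.e. }t\ge0,\qquad X(0)=\id.
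\ee
Here $X(y,t)$ is the position at time $t$ of the particle which starts at $y$, and $X(t)=X(\cdot,t)$. The equation says that particles which share a position move with the mean of their initial velocities.

Equation \eqref{Flow} makes sense in any dimension. Existence theorems for $d\ge2$ were stated by Sever \cite{Sever} and, for bounded continuous $v_0$, by Dermoune \cite{D2}. Both include stickiness at every time, which in \cite{D2} takes the form of a Markov property. However, Bressan and Nguyen \cite{BN} found data with continuous $v_0$ for which no such solution exists. Bianchini and Daneri \cite{BD} studied a larger class of solutions which may have several velocities at one point. They proved that the particles never meet for a comeager set of data in the weak topology. Measure valued solutions were constructed in \cite{CSW}, and convex integration was applied to related systems in \cite{Feireisl}. Mass concentrated on curves or surfaces has been evolved locally in time for analytic data \cite{BCH,CEH}. As Hynd and Kim \cite{HK} recently noted, the continuation of solutions past collisions for general data has remained an open problem when $d\ge 2$.

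We will solve \eqref{Flow} for all data in the plane and for a large class of data in every dimension.

\begin{thm}\label{main}
Let $\rho_0\in{\cal P}(\R^d)$ and $v_0\in L^2(\rho_0;\R^d)$. Assume that either
\begin{enumerate}[(A)]
\item $d=2$, or
\item $\rho_0$ is absolutely continuous and $v_0$ is approximately differentiable $\rho_0$ almost everywhere.
\end{enumerate}
Then \eqref{Flow} has a Borel solution $X$ with continuous trajectories such that $t\mapsto X(t)-\id$ is Lipschitz from $[0,\infty)$ into $L^2(\rho_0)$. It has the following properties.
\begin{enumerate}[(i)]
\item For almost every $s\ge0$, there are Borel maps $f_{t,s}$ such that $\rho_0$ almost everywhere
$$X(t)=f_{t,s}(X(s))\quad\text{for all }t\ge s.$$
\item For almost every $s\le t$,
$$\int|\dot X(t)|^2d\rho_0\le\int|\dot X(s)|^2d\rho_0\le\int|v_0|^2d\rho_0.$$
\item Given $T,\epsilon>0$, we can choose $X$ with $\|\dot X(t)-v_0\|_{L^2(\rho_0)}<\epsilon$ for almost every $t\le T$.
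\end{enumerate}
\end{thm}

\begin{rem}
Case (B) includes every finite energy velocity in $BV_{\rm loc}$ (Theorem 3.83 of \cite{AFP}), and in particular Sobolev and smooth velocities. Property $(i)$ says that particles which are together at time $s$ stay together. By Example 4 of \cite{BN}, it cannot be required for every $s$. By $(iii)$, there are infinitely many solutions whenever the free flow $\id+tv_0$ is not itself a solution. We do not claim a one-sided Lipschitz estimate like the one in \cite{Hynd}, and we do not treat arbitrary data when $d\ge3$.
\end{rem}

\begin{cor}\label{entropy}
Under the same hypotheses, set $\rho_t=X(t)_\#\rho_0$. There is a Borel $v$ with $\dot X(t)=v(X(t),t)$ for almost every $t$, and
\be\label{Ent}
\int_0^\infty\!\!\int S(v)(\partial_t\phi+v\cdot\nabla\phi)\,d\rho_tdt+\int S(v_0)\phi(\cdot,0)\,d\rho_0\ge0
\ee
for each convex $S:\R^d\to\R$ with $S(v_0)\in L^2(\rho_0)$ and each nonnegative $\phi\in C^\infty_c(\R^d\times[0,\infty))$. In particular, $\rho$ and $v$ is a weak solution pair of \eqref{SPS} with initial data $\rho_0$ and $v_0$.
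\end{cor}

The idea of the proof is as follows. The free flow fails to solve \eqref{Flow} only if different streams overlap during a set of times of positive measure. In that case, a small portion of one stream can be used to deflect another. With two deflection parameters we can steer a stream into countably many hyperplanes, where it avoids the other streams. The difficulty is that the overlap preceding these collisions must be removed by earlier deflections, and so on without end. Each earlier deflection makes the later collisions miss. Most of our work goes into finding collision patterns which can always be repaired. In the plane, mass carried by planes or quadrics in space-time needs separate treatment, as in the incidence theorem of Guth and Katz \cite{GK}.

We conclude with Baire's theorem, in the manner familiar from differential inclusions (see \cite{DS}). The idea of conditioning on the future of a trajectory, and the stability of the resulting equation under narrow limits, come from \cite{BD}.

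Section \ref{prelim} contains preliminary material. In Section \ref{trees}, we introduce collision trees and list the properties we need from them. These are verified for case (A) in Section \ref{plane} and for case (B) in Section \ref{higher}. The theorem and its corollary are proved in Section \ref{existence}.

\section{Preliminaries}\label{prelim}

\subsection{Measures and random lines}
We write $|\nu|$ for the mass of a finite measure $\nu$. The common part of two finite measures satisfies
$$|\lambda\wedge\nu|=\inf\left\{\int\psi\, d\lambda+\int(1-\psi)\,d\nu:\ \psi\text{ continuous},\ 0\le\psi\le1\right\}.$$
This quantity is subadditive in each argument and upper semicontinuous under narrow convergence.

A {\it line} is an affine function $z(t)=z(0)+t\dot z$. We identify it with its graph in space-time and with the point $(z(0),\dot z)$ of ${\cal L}=\R^{2d}$. The initial data define the probability measure
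$$\mu=(\id,v_0)_\#\rho_0$$
on ${\cal L}$. We equip $\Gamma=C([0,\infty);\R^d)$ with local uniform convergence.

A finite family of random lines $(z_i)$ is {\it diffuse} if the conditional law of $z_j$ given $z_i$ is almost surely nonatomic whenever $i\ne j$. This property passes to subfamilies, to countable mixtures, and to any law which is absolutely continuous with respect to the given one. It also passes to the union of two independent diffuse families whose members have nonatomic laws. We will enlarge probability spaces without comment.

\subsection{Overlap in the free flow}
Let $\lambda_0$ be the image of $e^{-t}dt\,d\mu(z)$, $t>0$, under $(t,z)\mapsto(t,z(t))$. Let $\mu_{t,x}$ be the corresponding conditional law of $z$, and define a symmetric measure on pairs of lines by
$$\Pi_0=\mathbf 1_{\{a\ne b\}}\int\mu_{t,x}(da)\,\mu_{t,x}(db)\,d\lambda_0(t,x).$$
We write $t(a,b)$ for the time at which two distinct lines meet. Observe that under $\Pi_0$
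\be\label{AC}
\text{the distributions of $(a,t(a,b))$ and $(b,t(a,b))$ are}\ll\mu\otimes dt.
\ee

We will work with the restriction $\Pi$ of $\Pi_0$ to a symmetric Borel set. Disintegrate it as $\Pi=h(a)\mu(da)\kappa_a(db)$ and call $a$ {\it active} if $h(a)>0$. By \eqref{AC}, the time $t(a,\cdot)$ has a density under $\kappa_a$. So $\kappa_a$ is nonatomic, and by symmetry no atom of $\mu$ is active. Let $\sigma(a)$ be the essential infimum of $t(a,\cdot)$ under $\kappa_a$, and put $\sigma(a)=\infty$ if $a$ is not active. Then $t(a,b)>\sigma(a)$ for $\Pi$ almost every pair. We require that
\be\label{Enough}
t(a,b)>\min\{\sigma(a),\sigma(b)\}\quad\text{for $\Pi_0$ almost every }(a,b).
\ee
This holds for $\Pi=\Pi_0$, which is our choice in case (B). In case (A), we choose $\Pi$ in Lemma \ref{quadric}.

Two random lines are {\it partners} if their joint law is $\ll\Pi$. Suppose $a$ is an active random line with law $\ll\mu$, and $s>\sigma(a)$ is a random time. To {\it draw a partner of $a$ before $s$} is to sample, given everything chosen so far, from $\kappa_a$ conditioned on $t(a,\cdot)<s$.

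\begin{lem}\label{basic}
(i) Drawing a partner of a member of a diffuse family yields a diffuse family.\\
(ii) There is a Borel map $\zeta$ with $\zeta(t,z(t))=z$ for $\mu\otimes dt$ almost every $(z,t)$ such that $t\le\sigma(z)$.
\end{lem}
\begin{proof}
For $(i)$, it suffices to sample $b$ from $\kappa_a$ itself. The law of $b$ given the old family is nonatomic. So is the law of $a$ given $b$, by the symmetry of $\Pi$. Any other member has the same law given $(a,b)$ as given $a$, and hence it is nonatomic given $b$. For $(ii)$, \eqref{Enough} shows that the restriction of $\mu_{t,x}$ to $\{\sigma\ge t\}$ is a multiple of a Dirac mass for $\lambda_0$ almost every $(t,x)$.
\end{proof}

\section{Collision trees}\label{trees}

\subsection{Basic properties}
A single line is a {\it tree} and is its own {\it root line}. Suppose two trees have distinct root lines $a,b$ which meet at a positive time later than all their collision times. For $\theta\in(0,1)$, we may {\it merge} them into a tree with root line $(1-\theta)a+\theta b$.

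The original lines $z_i$ are the {\it leaves}, the collisions are the {\it nodes}, and the pieces of lines cut out by the collisions are the {\it edges}. The underlying binary tree is the {\it shape}, which we picture with the leaves at the bottom. An edge is {\it compound} if it starts at a node. A node which joins two leaves is a {\it cherry}. We call a tree {\it simple} if any two edges, neither of which lies above the other, carry different lines.

Each leaf has a weight $m_i$, which is the product of the factors $\theta$ or $1-\theta$ on its way to the root. It also has a piecewise linear trajectory $\gamma_i\in\Gamma$ which follows these edges. For a finite Borel measure $\bQ$ on trees, we set
$$\eta(\bQ)=\int\sum_im_i\delta_{(z_i,\gamma_i)}\,d\bQ,\qquad \ell(\bQ)=\int\sum_im_i\delta_{z_i}\,d\bQ.$$
We call $\bQ$ a {\it plan} if $\ell(\bQ)\le C\mu$ for some $C$ and, almost surely, no leaf $z$ has a collision at or before time $\sigma(z)$. A plan is {\it full} if $\ell(\bQ)=\mu$.

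The leaves below an edge share their future trajectory, and their center of mass moves freely until that edge ends. Therefore, $\eta=\eta(\bP)$ satisfies
\be\label{Avg}
\int(\gamma(s)-z(s))\,\psi(\gamma|_{[t,\infty)})\,d\eta=0,\qquad
\int|\gamma(t)-\gamma(s)|^2d\eta\le(t-s)^2\int|v_0|^2d\rho_0
\ee
for each full plan $\bP$, all $0\le s\le t$, and all bounded continuous $\psi$.

\subsection{Approximation}
We say that plans $\bQ^n$ {\it approximate} $\bQ$ if $\eta(\bQ^n)\to\eta(\bQ)$ narrowly and $\ell(\bQ^n)\le\ell(\bQ)+o(1)\mu$. Successive approximations can be combined by a diagonal argument. If $\bQ$ is full, we can make $\bQ^n$ full by multiplying it by $1-o(1)$ and adding single lines.

To approximate a plan, it is enough to split it into countably many pieces, approximate finitely many of them, and drop the rest. So we may always assume that the shape and any other discrete data are fixed and that the weights are bounded below. After normalizing, we regard such a piece as a random tree. The next lemma accounts for the mass used in our constructions.

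\begin{lem}\label{trim}
Let $\bQ$ be a plan, and let $\bQ^n$ be measures on trees with a bounded number of leaves and $\eta(\bQ^n)\to\eta(\bQ)$. Suppose that the leaves are divided into heavy and light ones as follows.
\begin{enumerate}[(i)]
\item The weights of the heavy leaves are bounded below, $\nu_i^n=(z_i)_\#(m_i\bQ^n)$ converges to some $\nu_i$ in total variation, and $\sum\nu_i\le\ell(\bQ)$.
\item The weights of the light leaves tend to zero in measure. Their distributions under $\bQ^n$ are dominated by a fixed finite measure $\ll\mu$, up to errors of mass $o(1)$.
\end{enumerate}
Then $\ell(\bQ^n)\le\ell(\bQ)+o(1)\mu$ after we remove a part of mass $o(1)$ from $\bQ^n$.
\end{lem}
\begin{proof}
For each heavy leaf, multiply $\bQ^n$ by the density of $\nu_i^n\wedge\nu_i$ with respect to $\nu^n_i$, evaluated at $z_i$. This removes mass at most $C|(\nu_i^n-\nu_i)_+|$. Next discard trees so that the light weights are at most $\delta_n\to0$. As before, we can reduce the distributions of the light leaves to at most $\delta_n^{-1/2}\mu$ at the cost of mass $o(1)$.
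\end{proof}

\subsection{Flexible classes}
The {\it occupation measure} $\lambda(\bQ)$ of a plan is the measure on space-time given by
$$\int\psi\,d\lambda(\bQ)=\int\!\!\int_{\sigma(z)}^\infty\psi(t,\gamma(t))e^{-t}dt\,d\eta(\bQ)(z,\gamma).$$
For a fixed shape, it is the sum of the contributions $\lambda_e$ of the edges $e$.

\begin{defn}
A class ${\cal R}$ of plans is {\it flexible} if the following hold.
\begin{enumerate}[(R1)]
\item It contains $\mu$, viewed as a measure on single lines. It is closed under finite sums and contains every plan which is absolutely continuous with respect to a member.
\item For each member and each shape, the leaves form a diffuse family.
\item Each member is approximated by members concentrated on simple trees.
\item For each member $\bQ$ and finite measure $\nu$ on space-time, there are members $\bQ^n$ approximating $\bQ$ with $|\lambda(\bQ^n)\wedge\nu|\to0$.
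\end{enumerate}
\end{defn}

We will obtain (R4) by moving edges into hyperplanes. For $\xi\in\R^d\setminus\{0\}$ and a line $c$, set
$$\Phi(c)=(\xi\cdot c(0),\xi\cdot\dot c),\qquad H_{(p,q)}=\{(t,x):\xi\cdot x=p+qt\}.$$
Then $c\subset H_{\Phi(c)}$. Since parallel hyperplanes are disjoint, $\nu(H_\varphi)=0$ for Lebesgue almost every $\varphi\in\R^2$. Suppose that $c$ depends differentiably on some parameters and has two directional derivatives $u_1,u_2\in{\cal L}$ with
\be\label{Two}
u_1(t_0)=0,\qquad\dot u_1\ne0,\qquad u_2(t_0)\ne0
\ee
for some $t_0$. Then the derivative of $\Phi(c)$ has rank two as long as $\xi\cdot\dot u_1\neq0$ and $\xi\cdot u_2(t_0)\ne0$. If \eqref{Two} holds for almost every tree, Fubini's theorem provides one $\xi$ which works for almost every tree.

\section{Trajectories in the plane}\label{plane}
Throughout this section $d=2$, and we will construct a flexible class for arbitrary data. For lines $a,b$ we define
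$$[a,b]=(a(t)-b(t))\times(\dot a-\dot b),$$
where $\times$ is the scalar cross product. This bracket is symmetric and does not depend on $t$. It vanishes for coplanar lines, and two lines with different velocities meet exactly when it vanishes. If $a$ meets $k$, then
\be\label{Aff}
[(1-\theta)a+\theta k,b]=(1-\theta)[a,b]+\theta[k,b]
\ee
for every $b$. If $a$ meets both $k$ and $b$, then
\be\label{Tri}
[k,b]=(t(a,b)-t(a,k))\,(\dot k-\dot a)\times(\dot a-\dot b).
\ee
So when these two times differ, $[k,b]=0$ if and only if $k$ lies in the plane $\Sigma(a,b)$ spanned by $a$ and $b$.

\subsection{Planes and quadrics}
Choose countably many irreducible real polynomials $F_1,F_2,\dots$ in $(t,x)$ of degree one or two, so that the lines on which some $F_j$ vanishes have the largest possible $\mu$ measure. Let $Z_j$ consist of the lines for which $j$ is the first such index, and let $Z_0$ consist of the remaining lines. We call $Z_j$ a {\it planar} or a {\it quadric} class according to the degree of $F_j$. By maximality, $\mu_0=\mu|_{Z_0}$ gives no mass to the lines in the zero set of any nonzero polynomial of degree at most two. In particular, it is nonatomic.

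A line on which $F_j$ is not identically zero meets $\{F_j=0\}$ at most twice. In view of \eqref{AC}, the two lines of $\Pi_0$ almost every pair belong to the same class.

\begin{lem}\label{quadric}
We can choose $\Pi$ satisfying \eqref{Enough} with the following property. Let $a,b$ be partners in a quadric class, and let $k$ and $l$ be partners of $a$ and $b$, respectively, which meet them before $t(a,b)$. Then $[k,b]\,[a,l]<0$ almost surely.
\end{lem}
\begin{proof}
1. Fix $F=F_j$ of degree two. Let $q$ be its quadratic part in $x$, and let $\Delta(t)$ be the determinant of the symmetric $3\times3$ matrix of the conic $F(t,\cdot)$. Suppose $a,b\in Z_j$ meet at $(t,x)$, and set $w=\dot a-\dot b$ and $n=\nabla_xF(t,x)$.

By irreducibility, the restriction of $F$ to $\Sigma(a,b)$ is a nonzero multiple of the product of the affine equations of $a$ and $b$. Hence $q(w)\ne0$, and the space-time gradient of $F$ vanishes at no more than one point of $a$. At $(t,x)$ this gradient is orthogonal to $(1,\dot a)$ and $(1,\dot b)$. So $n\ne0$ and $n\cdot w=0$ for $\Pi_0$ almost every such pair. Translating $x$ to the origin, we compute $4\Delta(t)=-q(n^\perp)$. Therefore
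\be\label{Sign}
q(\dot a-\dot b)\,\Delta(t(a,b))<0.
\ee

2. If $\Delta\equiv0$, the class carries no pairs. Otherwise, the zeros of $\Delta$ cut $(0,\infty)$ into intervals $J_1<\dots<J_m$. At step $i=1,\dots,m$, we keep the pairs of lines in $Z_j\setminus(L_1\cup\dots\cup L_{i-1})$ which meet during $J_i$. We then let $L_i$ be the set of those lines at which the marginal of these pairs has positive density with respect to $\mu$. Outside the quadric classes we keep all pairs. This defines $\Pi$. A discarded pair which meets during $J_i$ contains a line of some $L_{i'}$ with $i'<i$, and $\sigma<\sup J_{i'}$ on $L_{i'}$. Thus \eqref{Enough} holds.

3. In the situation of the lemma, the three meeting times lie in the same $J_i$. Since $F(t,k(t))=0$, we have $n\cdot(k(t)-x)=-q(k(t)-x)$. Also $k(t)-x$ is a positive multiple of $\dot k-\dot a$. The same applies to $l$. By \eqref{Sign}, $n\cdot(\dot k-\dot a)$ and $n\cdot(\dot l-\dot b)$ have the same nonzero sign. As $n\cdot w=0$, so do $(\dot k-\dot a)\times w$ and $(\dot l-\dot b)\times w$. The claim now follows from \eqref{Tri}.
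\end{proof}

In the class $Z_0$, we can replace a line by a nearby one which misses its partner on a prescribed side. No mass is lost in doing so.

\begin{lem}\label{repair}
Let $\omega$ be a random element of a Polish space, and let $a,b$ be partners in $Z_0$ which are continuous functions of $\omega$. Fix a sign $\pm$. There are copies $\omega^n$ of $\omega$ such that $\omega^n\to\omega$ in probability and
$$\mathbb P\big(\pm[a(\omega^n),b(\omega)]>0\big)\to1.$$
Moreover, the law of $(\omega,\omega^n)$ is absolutely continuous with respect to the product of its marginals.
\end{lem}
\begin{proof}
It suffices to work on each cell of a fine countable partition. After a rotation, we may then assume that $a\in A$ and $b\in B$ for bounded sets $A,B$ with $\dot a_1-\dot b_1\ge c>0$ on all of $A\times B$. Let $(t,x_1,x_2)$ be the meeting point.

1. We claim that the law of $x_2$ given $(t,x_1)$ is nonatomic. If not, the meeting point lies with positive probability on the graph of a Borel function of $(t,x_1)$. Only countably many points lie on a set of lines of positive $\mu_0$ measure, and the meeting point almost surely avoids them. So there is a compact subset $G$ of the graph which avoids these points and has positive probability. By \eqref{AC}, there is an event of probability $p>0$ on which the meeting point is in $G$ and the distributions of $(a,t)$ and $(b,t)$ are at most $C\mu_0\otimes dt$.

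Cover the projection of $G$ by $O(r^{-2})$ grid squares $R$ of side $r$. Let $p_R$ be the probability that this event occurs with $(t,x_1)\in R$. Let $A_R$ and $B_R$ consist of the lines in $A$ and $B$ which meet $G$ above $R$. Then $p_R\le Cr\mu_0(A_R)$ and $p_R\le Cr\mu_0(B_R)$. By the Cauchy--Schwarz inequality,
$$\sum_R\mu_0(A_R)\mu_0(B_R)\ge\frac1{C^2r^2}\sum_Rp_R^2\ge c'p^2.$$
Because the slopes are separated, each pair belongs to a bounded number of the sets $A_R\times B_R$. So their union has $\mu_0\otimes\mu_0$ measure bounded below, independently of $r$. A pair which belongs to this union for infinitely many $r=1/n$ meets at a point of $G$, as $G$ is a compact graph. Consequently, the pairs which meet in $G$ have positive $\mu_0\otimes\mu_0$ measure.

The lines through any one point of $G$ are $\mu_0$ null. Fubini's theorem therefore gives lines $b_1,b_2,b_3$ such that the lines meeting them at three distinct points have positive $\mu_0$ measure. Some nonzero polynomial of degree at most two vanishes on $b_1,b_2,b_3$, since this imposes nine linear conditions on ten coefficients. It also vanishes on each line meeting them at three distinct points. This contradicts the definition of $Z_0$.

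2. The conditional distribution function of $x_2$ given $(t,x_1)$, evaluated at $x_2$, is thus a variable $U$ which is conditionally uniform on $(0,1)$. Sample $\omega'$ from the conditional law of $\omega$ with the same $(t,x_1)$ and with $U'=U\mp\delta$ modulo one. Then $\omega'$ is a copy of $\omega$, and
$$[a',b]=-(x_2'-x_2)(\dot a_1'-\dot b_1)$$
has the required sign with probability $1-\delta$.

Closeness and the strict sign are open conditions on $(\omega,\omega')$. On each product of cells of a much finer partition, replace the coupling by the multiple of the product measure with the same mass. This preserves the marginals, gives absolute continuity, and changes the coupling arbitrarily little in the narrow topology.
\end{proof}

\subsection{Projectiles}
A line may be deflected by one of its partners, or by a particle which has itself been deflected.

\begin{defn}
Let $a$ be a random line. A {\it projectile} for $a$ of order zero is a partner $k$ of $a$, which is its only member and also its line. A projectile of order $n+1$ consists of a partner $l$ of $a$, a random line $a'$, a projectile $K'$ of order $n$ for $a'$ with line $k'$, and a random $\beta\in(0,1)$. Its members are $l$, $a'$ and the members of $K'$. Its line
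$$k=(1-\beta)a'+\beta k'$$
must meet $a$ later than $t(a,l)$ and $t(a',k')$, and
\be\label{Proj}
[a',a]\ne0,\qquad[l,k]\ne0.
\ee
We also require that $a$ and the members form a diffuse family. The order may be random.
\end{defn}

These requirements are preserved by countable mixtures and by absolutely continuous changes of the underlying probability. Note that $t(a,k)>\sigma(a)$ for every projectile.

For $r>0$, consider the Borel sets $E\subset Z_0\times Z_0$ with the following property: if $(a,b)$ is distributed according to the normalization of $\Pi|_E$, there is a projectile for $a$ whose line satisfies
\be\label{Mov}
k\not\subset\Sigma(a,b),\qquad t(a,k)<\sigma(a)+r.
\ee
We count null sets among them. This collection is closed under subsets and countable unions, so it has a largest member ${\cal M}_r$ up to $\Pi$ null sets. Put ${\cal M}=\bigcap_n{\cal M}_{1/n}$. We call a pair $(a,b)$ {\it flat} if it is in a planar class, or if it is in $Z_0\times Z_0$ and neither $(a,b)$ nor $(b,a)$ belongs to ${\cal M}$.

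\begin{lem}\label{aim}
Let $\omega,a,b$ be as in Lemma \ref{repair} with $(a,b)\in{\cal M}$, and let $\epsilon>0$. On events whose probability tends to one, there are projectiles $(l,a^n,K^n,\beta^n)$ for $b$ with the following properties.
\begin{enumerate}[(i)]
\item $a^n=a(\omega^n)$ for copies $\omega^n$ of $\omega$, and $\omega^n\to\omega$ and $\beta^n\to0$ in probability.
\item The line of the projectile is not contained in $\Sigma(a,b)$.
\item The partner $l$ is drawn before $\sigma(b)+\epsilon$, and the line of $K^n$ meets $a^n$ before $\sigma(a^n)+\epsilon$.
\item $(a^n,K^n)$ is selected from three candidates whose laws do not depend on $n$. The joint law of the candidates and $(\omega,l)$ is absolutely continuous with respect to the product of these two marginals.
\end{enumerate}
\end{lem}
\begin{proof}
Take projectiles for $a$ satisfying \eqref{Mov} with $r=1,1/2,\dots$. Their meeting times with $a$ exceed $\sigma(a)$ and tend to it. So we can select three of them, with lines $k_1,k_2,k_3$, which meet $a$ at distinct times before $\min\{t(a,b),\sigma(a)+\epsilon\}$ and for which the $[k_j,b]$ have the same sign. This sign is nonzero by \eqref{Tri}. We treat the event on which it is positive, the other case being the same.

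Draw a partner $l$ of $b$ before $\min\{t(a,b),\sigma(b)+\epsilon\}$. Adjoin all these data to $\omega$ and apply Lemma \ref{repair}. With probability tending to one, $[a^n,b]<0<[k_j^n,b]$. By \eqref{Aff}, the lines
$$c_j=(1-\beta_j)a^n+\beta_jk_j^n,\qquad\beta_j=\frac{[a^n,b]}{[a^n,b]-[k_j^n,b]},$$
meet $b$. In probability, $\beta_j\to0$ and $t(c_j,b)\to t(a,b)$.

The $c_j$ pass through three distinct points of $a^n$. Since $[a^n,b]\neq0$, a plane containing $b$ contains at most one of these points. So one of the $c_j$ lies in neither $\Sigma(a,b)$ nor $\Sigma(b,l)$. We select it. Then \eqref{Proj} follows from \eqref{Tri}, and diffuseness follows from $(iv)$.
\end{proof}

\begin{cor}\label{flat}
For $\Pi$ almost every flat pair $(a,b)$, there is $r>0$ such that $\kappa_a$ almost every $k$ with $t(a,k)<\sigma(a)+r$ lies in $\Sigma(a,b)$ and forms a flat pair with $a$.
\end{cor}
\begin{proof}
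This is clear in a planar class. For the class $Z_0$, we fix $r=1/n$ and show that the conclusion holds for almost every $(a,b)\notin{\cal M}_r$. Otherwise, one of the following occurs for a set of triples $(a,b,k)$ of positive measure, with $(a,b)\notin{\cal M}_r$ and $t(a,k)<\sigma(a)+r$.

If $k\not\subset\Sigma(a,b)$, then $k$ is a projectile satisfying \eqref{Mov}. If $k\subset\Sigma(a,b)$ and $(a,k)\in{\cal M}$, such a projectile exists because $\Sigma(a,k)=\Sigma(a,b)$. If $k\subset\Sigma(a,b)$ and $(k,a)\in{\cal M}$, Lemma \ref{aim} applied to $(k,a)$ provides one with positive probability. Each case contradicts the maximality of ${\cal M}_r$.
\end{proof}

\subsection{Regular trees}
Consider a node whose incoming edges are both compound, with lines
$$a=(1-\alpha)a_0+\alpha a_1,\qquad b=(1-\beta)b_0+\beta b_1.$$
We call it {\it skew} if $[a_0,b]\ne[a_1,b]$ and $[a,b_0]\ne[a,b_1]$. We call it {\it flat} if all the leaves below it lie in one plane and all the cherries below it are flat pairs. A tree is {\it regular} if each node is a cherry, a skew node or a flat node. Let ${\cal R}$ be the class of plans on regular trees for which the leaves are diffuse and the two leaves of each cherry are partners.

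Regular trees can be {\it readjusted} after a small perturbation. Suppose we move the leaves slightly, in such a way that the leaves of each cherry still meet and the leaves below each flat node remain in its plane. We proceed upward through the tree. At a flat node, the incoming lines still meet because they are coplanar. At a skew node, \eqref{Aff} lets us restore $[a,b]=0$ by a small change of either $\alpha$ or $\beta$, which alters no edge below $a$ or $b$. Skewness and the order of the collision times are open conditions, and no flat node lies above a skew node. So we obtain a nearby tree in which skew nodes remain skew. The same procedure applies after a small change of the parameter $\theta$ of one node.

\begin{lem}\label{refine}
Let $\bQ\in{\cal R}$ and $\epsilon>0$. Then $\bQ$ is approximated by members of ${\cal R}$ in which, apart from mass $o(1)$, each leaf $z$ of a cherry with time $t$ has been replaced by a leaf $z'$ such that
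\begin{enumerate}[(i)]
\item $\sigma(z')=\sigma(z)+o(1)$, and the weights of $z$ and $z'$ differ by $o(1)$;
\item the first collision of $z'$ is before $\sigma(z')+\epsilon$, and its second collision is before $t+o(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
We treat the cherries $(a,b)$ one at a time. We will replace $a$ and $b$ by trees whose root lines meet and are close to $a$ and $b$. We then readjust the nodes above and apply Lemma \ref{trim}. All partners of a line $z$ are drawn before $\min\{t(a,b),\sigma(z)+\epsilon\}$, and they preserve diffuseness by Lemma \ref{basic}.

\underline{Case 1: the pair is flat}. Draw partners $k$ of $a$ and $l$ of $b$ so early that Corollary \ref{flat} applies. Merge them into $a$ and $b$ with small weights. The resulting lines lie in $\Sigma(a,b)$ and meet at a flat node. Flat nodes above remain flat.

In the other two cases, there is no flat node above the cherry.

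\underline{Case 2: the pair is in a quadric class}. Draw partners $k$ and $l$, and merge them into $a$ and $b$ with weights $\alpha$ and $\beta$. The resulting lines meet if
$$\alpha(1-\beta)[k,b]+\beta(1-\alpha)[a,l]+\alpha\beta[k,l]=0.$$
By Lemma \ref{quadric}, this equation has arbitrarily small positive solutions, and the new node is skew.

\underline{Case 3: $(a,b)\in{\cal M}$, possibly after exchanging $a$ and $b$}. We first observe that a line $b$ and a projectile for it with line $k$ yield two trees, with root lines arbitrarily close to $b$ and $k$, which merge into a regular tree. For order zero, this tree is a cherry. For a projectile $(l,a',K',\beta)$, apply the claim inductively to $a'$ and $K'$, and merge the two trees with parameter $\beta$. Merge $l$ into $b$ with a small weight. By \eqref{Aff} and \eqref{Proj}, a small change of $\beta$ makes the two root lines meet, and the node so formed is skew.

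Now apply this to the projectiles of Lemma \ref{aim}, with $\omega$ consisting of the whole tree and $\sigma(a)$. After splitting the plan and the candidates into countably many pieces, we may assume that the orders are bounded. The leaf $a$ is replaced by $a^n$. Its weight differs in probability by $o(1)$ from its weight in the copy $\omega^n$, so its weighted distribution converges in total variation to that of $a$. The other new leaves are light. Part $(iv)$ of Lemma \ref{aim} gives diffuseness and the second hypothesis of Lemma \ref{trim}.
\end{proof}

\begin{prop}\label{flexA}
The class ${\cal R}$ is flexible.
\end{prop}
\begin{proof}
(R1) and (R2) hold by definition.

\underline{(R3)}. Distinct leaves almost surely carry distinct lines, and so do the two edges entering a node. In any other pair of edges $e,e'$ with neither above the other, we may suppose that $e$ is compound. Change the parameter $\theta$ at its starting node. Readjust using the sibling of $e$ at the next node, and using the edges above $e$ afterward. This moves the line of $e$ and fixes that of $e'$. Finitely many such changes make the tree simple.

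\underline{(R4)}. Fix $\epsilon>0$. Merge each active single line with a light partner, and then apply Lemma \ref{refine} twice. Apart from small mass, each active leaf $z$ now has its second collision before $\sigma(z)+2\epsilon$. So the edges which start at a leaf or a cherry contribute mass $O(\epsilon)$ to the occupation measure.

Any other edge $e$ has a line $c=(1-\theta)a+\theta b$ which starts at a skew or flat node, at some time $t_0$. We regard $c$ as a function of $(\theta,\alpha)$. At a flat node we keep $\beta$ fixed, and at a skew node we determine it from $[a,b]=0$. Let $u_1=\partial_\theta c=b-a$ and $u_2=\partial_\alpha c$. At a flat node,
$$u_2(t_0)=(1-\theta)(a_1(t_0)-a_0(t_0))\ne0$$
because $a_0$ and $a_1$ met earlier. At a skew node, differentiating $[a,b]=0$ gives
$$u_2(t_0)\times(\dot a-\dot b)=[a_1,b]-[a_0,b]\ne0.$$
Thus \eqref{Two} holds. For a suitable $\xi$, the map $(\theta,\alpha)\mapsto\Phi(c)$ is a local diffeomorphism for almost every tree.

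Choose a countable dense set of $\varphi\in\R^2$ with $\nu(H_\varphi)=0$. By an arbitrarily small measurable change of $(\theta,\alpha)$, we can put $\Phi(c)$ in this set. We readjust as in the proof of (R3), which leaves $c$ alone. The leaves have not changed and their weights have changed little, so Lemma \ref{trim} applies. Now $\lambda_e\wedge\nu=0$. We do this for each such edge in turn. By upper semicontinuity, the later changes can be made so small that $\sum_e|\lambda_e\wedge\nu|<\epsilon$ for these edges.
\end{proof}

\section{Trajectories in higher dimensions}\label{higher}
We now assume (B). By Theorem 3.1.16 of \cite{Federer}, a function which is approximately differentiable almost everywhere on a set agrees with a $C^1$ function outside a subset of arbitrarily small Lebesgue measure. So there are disjoint Borel sets $E_n$ which carry $\rho_0$, and $g_n\in C^1(\R^d;\R^d)$ with $v_0=g_n$ on $E_n$. We label each leaf by its index, so that $z_i=(y_i,g_{n_i}(y_i))$ with $y_i\in E_{n_i}$.

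\subsection{Coordinates on trees}
We will also use {\it generalized} trees. For these we drop the conditions $y_i\in E_{n_i}$ and $\theta\in(0,1)$, as well as the order of the collision times. The {\it parameters} of a tree are the times and the numbers $\theta$ of its nodes.

We define {\it nondegenerate} trees recursively, in such a way that the parameters and any one $y_i$ are local $C^1$ coordinates on the generalized trees with given shape and labels. A single line is nondegenerate. The merger of two nondegenerate trees at time $t$ is nondegenerate if, for both of them, the position $c(t)$ of the root line has an invertible derivative with respect to $y_i$ at fixed parameters. By the inverse function theorem, the parameters and the position of the last collision are then coordinates on the merged tree. This position can in turn be replaced by any $y_i$.

Let ${\cal R}$ be the class of plans which are concentrated on nondegenerate trees and are absolutely continuous in these coordinates. We will use two observations about first order variations of such trees.
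\begin{enumerate}[(a)]
\item If the only parameter which varies is $\theta$ at the starting node of an edge, then the line of that edge varies. Otherwise its starting point, and hence the two incoming lines, would be fixed while $\theta$ varies.
\item Let $a,b$ enter a node at time $t_0$, and let leaf $i$ be $a$ or lie below $a$. If we increase $t_0$ at unit rate with $y_i$ and the other parameters fixed, then $a$ is fixed and the variation $u$ of $b$ satisfies $u(t_0)=\dot a-\dot b\ne0$.
\end{enumerate}

\begin{lem}\label{perturb}
Let $(p,p')$ be smooth coordinates for the parameters. Suppose that a random nondegenerate generalized tree has $p'=0$, and that $(y_i,p)$ has a density. Keep $(y_i,p)$ and replace $p'$ by an independent random vector which has a density and tends to zero. Then the law of each $(y_j,p)$ converges in total variation, and each Borel function of $y_j$ converges in probability.
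\end{lem}
\begin{proof}
The new tree is defined with probability tending to one. Locally, the maps $(y_i,p)\mapsto(y_j,p)$ are diffeomorphisms which converge in $C^1$ as $p'\to0$. The first claim follows from the change of variables formula and the density of continuous functions in $L^1$. The second then follows from Lusin's theorem.
\end{proof}

In particular, the conditions that $y_j\in E_{n_j}$ and that the first collision of $z_j$ is after $\sigma(z_j)$, or before $\sigma(z_j)+\epsilon$, persist with probability tending to one. We discard the exceptional trees and apply Lemma \ref{trim} whenever we use this lemma.

\subsection{Removing the overlap}
\begin{prop}\label{flexB}
The class ${\cal R}$ is flexible.
\end{prop}
\begin{proof}
(R1) is clear. For (R2), apply (b) at the node where leaves $i$ and $j$ first join. It shows that $y_j$ has a nonzero derivative at fixed $y_i$, so its level sets are Lebesgue null in the parameters. Next suppose that $e$ is compound and neither of $e,e'$ lies above the other. By (a), we can vary the line of $e$ while fixing the tree below $e'$. So almost every tree is simple, which gives (R3). We will prove (R4) in three steps.

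\underline{Step 1: early collisions}. Fix $\epsilon>0$ and an active leaf $z_i$. Draw a partner before both $\sigma(z_i)+\epsilon$ and the first collision of $z_i$, and attach it with $\theta=0$. The new collision time $s$ has a conditional density. By \eqref{AC}, $\det(I+sDg_n(y))\ne0$ almost surely for both lines. So this generalized tree is nondegenerate, and we apply Lemma \ref{perturb} with $p'=\theta>0$. After we do this for each original active leaf, the edges which are not compound contribute mass $O(\epsilon)$ to the occupation measure.

We will treat the compound edges one at a time, from the bottom to the top. Later steps will replace an edge by a family of nearby edges with nearly the same total weight. By upper semicontinuity, it is therefore enough to treat one compound edge $e$.

\underline{Step 2: three copies}. If $e$ is the root edge, we leave the tree as it is. Otherwise its line $c$ merges with a line $b$ at a point $(t_0,x_0)$. We replace the tree below $e$ by three identical copies, each with a third of its weight. They merge with $b$ successively, at times $t_1=t_2=t_3=t_0$. This generalized tree is nondegenerate. We claim that for each copy of $e$ and each leaf $i$, there are two variations of the whole tree which fix $y_i$ and under which the line of that copy satisfies \eqref{Two}.

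If leaf $i$ lies below that copy, we vary $\theta$ and the time of its starting node, and use (b). This also covers the root edge.

Otherwise, choose a second copy which does not contain leaf $i$. For $u_1$, keep the three collision points fixed, and vary $\theta$ at the starting nodes of the two copies in opposite directions. Their lines have opposite variations, which vanish at $t_0$ and are nonzero by (a).

For $u_2$, fix the tree below $b$ and all parameters except $t_1,t_2,t_3$. Let $c_j$ be the line of the $j$th copy, let $b_0=b$, and let $b_j$ be the line after the $j$th merger. Then
$$(\delta c_j)(t_0)=(\delta b_{j-1})(t_0)+(\dot b_{j-1}-\dot c)\,\delta t_j.$$
Each $\dot b_{j-1}-\dot c$ is a positive multiple of $w=\dot b-\dot c$. So we can make $(\delta c_j)(t_0)$ equal to $w$, $-w$ and $0$ for the given copy, the second copy and the remaining copy, respectively. By nondegeneracy, the first two copies have opposite variations and the remaining one is fixed.

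In both cases $\delta b_3=0$, so the variation extends by zero to the rest of the tree. This proves the claim.

Choose $\xi$ as in Section \ref{trees}. For the line $c_j$ of each copy and for each $i$, the map $(\Phi(c_j),y_i)$ is almost surely a submersion. This is an open condition. We apply Lemma \ref{perturb}, with $p'$ measuring the differences between the parameters, weights and merging times of the copies, and with $t_1<t_2<t_3$. The two short edges between these times contribute mass $o(1)$ to the occupation measure. We obtain a member $\bQ$ of ${\cal R}$ under which each $(\Phi(c_j),y_i)$ has a density.

\underline{Step 3: concentration}. Fix one copy and write $\Phi=\Phi(c_j)$. Let $\chi\ge0$ be bounded and $h\Z^2$ periodic, with mean one and with support within distance $r$ of $h\Z^2$. Let $U$ be uniform on $[0,h]^2$, and set
$$\bQ'=\chi(\Phi-U)\,\bQ.$$
If $g\in L^1(\R^2)$ and $g_h$ is its average over the grid squares of side $h$, then
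$$\E\left|\int g(\varphi)\chi(\varphi-U)\,d\varphi-\int g\,d\varphi\right|\le\|g-g_h\|_{L^1}.$$
The right side tends to zero with $h$, independently of $r$. We apply this to the density of $\Phi_\#(\psi\bQ)$ for bounded $\psi$, and to the conditional density of $\Phi$ given $y_i$ under $m_i\bQ$. It follows that, in probability as $h\to0$, $\bQ'\to\bQ$ narrowly and the weighted distribution of each leaf converges in total variation. So Lemma \ref{trim} applies.

The part of the occupation measure of this copy with $|\Phi|>R$ or $t>R$ has small expected mass when $R$ is large. The rest lies within distance $C_Rr$ of finitely many hyperplanes $H_\varphi$ with $\varphi\in U+h\Z^2$. These are almost surely $\nu$ null. Choosing first $R$, then $h$, then $r$, and finally a value of $U$, we make its common part with $\nu$ as small as we wish. Since $\bQ'\ll\bQ$, we can repeat this step for the other two copies.
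\end{proof}

\section{Existence theory}\label{existence}
We now fix a flexible class ${\cal R}$, which is provided by Proposition \ref{flexA} or Proposition \ref{flexB}.

\subsection{A category argument}
For $\gamma,\gamma'\in\Gamma$, set
$${\sf d}_s(\gamma,\gamma')=\sup_{t\ge s}e^{-t}\min\{1,|\gamma(t)-\gamma'(t)|\}.$$
For a finite measure $\eta$ on ${\cal L}\times\Gamma$, we define
$$D_0(\eta)=\inf_f\int{\sf d}_0(\gamma,f(z))\,d\eta,\qquad
D(\eta)=\inf_f\int\!\!\int_0^\infty{\sf d}_s\big(\gamma,f(s,\gamma(s))\big)e^{-s}ds\,d\eta.$$
The infima are over Borel maps $f$ into $\Gamma$, which we call {\it predictors}. Any predictor is a limit in measure of continuous ones, so $D_0$ and $D$ are narrowly upper semicontinuous. If $D_0(\eta)=0$, then $\gamma$ is a Borel function of $z$. If $D(\eta)=0$, then $\gamma|_{[s,\infty)}$ is a Borel function of $\gamma(s)$ for almost every $s$. Both facts follow by taking a minimizing sequence whose errors tend to zero almost everywhere. We abbreviate $D(\eta(\bQ))$ to $D(\bQ)$, and likewise for $D_0$.

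Let ${\cal X}$ be the narrow closure of $\{\eta(\bP):\bP\in{\cal R}\text{ is full}\}$. It is nonempty and completely metrizable.

\begin{lem}\label{color}
For each $\epsilon>0$, the measures $\eta(\bP)$ for which $\bP\in{\cal R}$ is full, is concentrated on simple trees, and satisfies $D_0(\bP)<\epsilon$ are dense in ${\cal X}$.
\end{lem}
\begin{proof}
By (R3), we may start with a full plan on simple trees. We replace a small part of it by single lines, so that the other trees form finitely many pieces $\bQ_k$. In each piece the shape is fixed, the weights are bounded below, and $\gamma_i$ is within ${\sf d}_0$ distance $\epsilon/2$ of a fixed path $\gamma_{k,i}$. Write $(z_i)_\#(m_i\bQ_k)=h_{k,i}\mu$, so that $\sum h_{k,i}\le1$.

Assign independent uniform variables to the cubes of a grid in ${\cal L}$. Using the variable of its cube, give each line $z$ the color $(k,i)$ with probability $h_{k,i}(z)$, and no color otherwise. Let $C_{k,i}$ be the set of lines with color $(k,i)$. For a tree in the $k$th piece, put
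$$W=\prod_j\frac{\mathbf 1_{C_{k,j}}(z_j)}{h_{k,j}(z_j)},\qquad W_i=\prod_{j\ne i}\frac{\mathbf 1_{C_{k,j}}(z_j)}{h_{k,j}(z_j)}.$$
We set both equal to zero if two leaves share a cube. Let $\bQ_{k,i}^z$ be the conditional probability of $m_i\bQ_k$ given $z_i=z$. As the mesh tends to zero,
\be\label{LLN}
\int\psi W\,d\bQ_k\to\int\psi\,d\bQ_k\qquad\text{and}\qquad\int W_i\,d\bQ^z_{k,i}\to1
\ee
in mean, for each bounded $\psi$ and almost every $z$.

Indeed, the expectations of $W$ and $W_i$ are at most one, and by (R2) they are eventually equal to one for almost every tree. Also by (R2), two independently sampled trees almost surely have no common leaf, apart from $z$ in the conditional case. So the corresponding products are eventually independent. On the trees with $\min_jh_{k,j}(z_j)\ge\delta$ the products are bounded, and the variances of the integrals tend to zero by dominated convergence. Sending $\delta\to0$ gives \eqref{LLN}.

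The density of $(z_i)_\#(m_iW\bQ_k)$ with respect to $\mu$ is $\mathbf 1_{C_{k,i}}(z)\int W_i\,d\bQ_{k,i}^z$. By \eqref{LLN}, it differs from $\mathbf 1_{C_{k,i}}$ by $o(1)$ in $L^1(\mu)$, in mean. We fix a coloring for which all these errors are small. As in the proof of Lemma \ref{trim}, we remove small mass from $W\bQ_k$ so that these densities are at most $\mathbf 1_{C_{k,i}}$. We then add single lines to obtain a full plan. It belongs to ${\cal R}$ by (R1), and its measure $\eta$ is close to the original one. The predictor which equals $\gamma_{k,i}$ on $C_{k,i}$, and equals $z$ on uncolored lines, has error at most $\epsilon/2+o(1)$.
\end{proof}

\begin{lem}\label{dense}
For each $\epsilon>0$, the open set $\{D_0<\epsilon,\ D<4\epsilon\}$ is dense in ${\cal X}$.
\end{lem}
\begin{proof}
Take $\bP$ as in Lemma \ref{color}. In a simple tree, the position determines the edge at all but finitely many times. So each simple tree has a continuous predictor with error less than $\epsilon$ in the definition of $D$, and this predictor also works for nearby trees. Hence we can write
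$$\bP=\bQ_1+\dots+\bQ_N+\bQ_\infty,\qquad\sum_{k=1}^ND(\bQ_k)<\epsilon,\qquad|\bQ_\infty|<\epsilon.$$
For $k=1,\dots,N$ in turn, apply (R4) to $\bQ_k$ with $\nu=\lambda_0+\dots+\lambda_{k-1}$, and let $\lambda_k$ be the occupation measure of the result. Then make the sum full, placing the added single lines in $\bQ_\infty$. By upper semicontinuity, we can preserve the two strict inequalities above and $D_0(\bP)<\epsilon$. In addition, we can arrange that
$$\sum_{0\le j<k\le N}|\lambda_j\wedge\lambda_k|<\epsilon.$$

Partition space-time into sets $B_0,\dots,B_N$ such that $\lambda_k$ has the largest density on $B_k$, relative to $\sum_j\lambda_j$. Then $\sum_k\lambda_k(B_k^c)<\epsilon$. On $B_k$ with $k\ge1$, use a good predictor for $D(\bQ_k)$. On $B_0$, use $f\circ\zeta$, where $f$ is a good predictor for $D_0(\bP)$ and $\zeta$ is from Lemma \ref{basic}.

For $s\le\sigma(z)$ we have $\gamma(s)=z(s)$. The distribution of these points is dominated by $\lambda_0$, and $\zeta$ recovers $z$ from them. For $s>\sigma(z)$, the distribution of the points belonging to $\bQ_k$ is dominated by $\lambda_k$. Therefore,
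\[
D(\bP)\le D_0(\bP)+\sum_{k=1}^ND(\bQ_k)+|\bQ_\infty|+\sum_{k=0}^N\lambda_k(B_k^c)<4\epsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{dense} and Baire's theorem, $\{D_0=D=0\}$ is dense in ${\cal X}$. Let $\eta$ belong to this set. Its first marginal is $\mu$, and $\gamma(0)=z(0)$ almost surely. The inequality in \eqref{Avg} passes to narrow limits by lower semicontinuity. It makes $\gamma(s)-z(s)$ uniformly integrable, so the identity in \eqref{Avg} passes to the limit as well.

Since $D_0(\eta)=0$ and $z=(y,v_0(y))$, we have $\gamma=X(y,\cdot)$ for a Borel map $X$. By \eqref{Avg}, $X-\id$ is Lipschitz with values in $L^2(\rho_0)$, and so it is differentiable almost everywhere. Part $(i)$ follows from $D(\eta)=0$.

Let ${\cal G}_t$ be the $\sigma$-algebra generated by $\{X(\tau):\tau\ge t\}$, completed with null sets. By \eqref{Avg},
$$\E_{\rho_0}[X(t)-X(s)-(t-s)v_0\,|\,{\cal G}_t]=0,\qquad s\le t.$$
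At a time $t$ of differentiability, we divide by $t-s$ and send $s\uparrow t$. The right difference quotients show that $\dot X(t)$ is ${\cal G}_t$ measurable. Thus
\be\label{Mart}
\dot X(t)=V_t:=\E_{\rho_0}[v_0|{\cal G}_t].
\ee
By $(i)$, ${\cal G}_t$ is generated by $X(t)$ for almost every $t$. This proves \eqref{Flow}. As the ${\cal G}_t$ decrease, Jensen's inequality gives $(ii)$.

Finally, for $t\le T$ we have
$$\|V_t-v_0\|_{L^2(\rho_0)}^2=\|v_0\|_{L^2(\rho_0)}^2-\|V_t\|_{L^2(\rho_0)}^2\le\|v_0\|_{L^2(\rho_0)}^2-\int|\gamma(T+1)-\gamma(T)|^2d\eta.$$
The right side is upper semicontinuous in $\eta$ and vanishes at the free flow $\eta(\mu)\in{\cal X}$. Choosing $\eta$ close to $\eta(\mu)$ gives $(iii)$.
\end{proof}

\subsection{From the flow to a solution of the SPS}
\begin{proof}[Proof of Corollary \ref{entropy}]
Let $v(X(t),t)$ be the conditional expectation of $v_0$ given $(X(t),t)$, with respect to $e^{-t}dt\,d\rho_0$. By \eqref{Flow} and \eqref{Mart}, $v(X(t),t)=\dot X(t)=V_t$ for almost every $t$. The function $S(V_t)$ lies between an affine function of $V_t$ and $\E_{\rho_0}[S(v_0)|{\cal G}_t]$. So it is bounded in $L^2(\rho_0)$.

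Set $\phi_t=\phi(X(t),t)$, which is nonnegative and ${\cal G}_t$ measurable. For $h>0$, Jensen's inequality gives
$$\int S(V_t)\phi_{t+h}\,d\rho_0\ge\int S(V_{t+h})\phi_{t+h}\,d\rho_0.$$
Integrating in time and applying Jensen's inequality once more, we find
$$\int_0^\infty\!\!\int S(V_t)\frac{\phi_{t+h}-\phi_t}{h}\,d\rho_0dt\ge-\frac1h\int_0^h\!\!\int S(V_t)\phi_t\,d\rho_0dt\ge-\frac1h\int_0^h\!\!\int S(v_0)\phi_t\,d\rho_0dt.$$
The map $t\mapsto\phi_t$ is Lipschitz in $L^2(\rho_0)$ with derivative $(\partial_t\phi+v\cdot\nabla\phi)(X(t),t)$. Sending $h\to0$ gives \eqref{Ent}. The choices $S=\pm1$ and $S(v)=\pm v_j$ yield the weak form of \eqref{SPS} with its initial conditions.
\end{proof}

\end{document}
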